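# Atoms in hyperstrong magnetic fields bind 2Z + o(Z) electrons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb, Solovej and Yngvason showed that a nucleus of charge $Z$ in a constant magnetic field $B\gg Z^3$ binds at least $2Z-o(Z)$ electrons, and conjectured that this is sharp. The best known upper bound has been of order $Z\ln^2(B/Z^3)$. For the full three-dimensional Pauli Hamiltonian we prove the upper bound $2Z+o(Z)+O(\ln\ln B)$, with a quantitative error. This proves the conjecture for all fields with $\ln\ln B=o(Z)$. With no upper restriction on $B$, we show that any further electrons have exponentially small binding energies.

## 1. Introduction

Write $x=(y,z)\in\mathbb R^2\times\mathbb R$, $r=|y|$, $\mathbf e=(0,0,1)$ and $A(x)=\frac12B\,\mathbf e\times x$. Put $\Pi=-i\nabla+A$. The Pauli operator is
$$T=(\sigma\cdot\Pi)^2=\Pi^2+B\sigma_3\ \ge\ p_z^2 .$$
For real $Z\ge1$ consider
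$$H_n=\sum_{i=1}^n\Big(T_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\qquad\text{on }\ \bigwedge^nL^2(\mathbb R^3;\mathbb C^2).$$
Let $E_n=\inf\operatorname{spec}H_n$ and $E_0=0$. There are two usual definitions of the maximal number of electrons:

- $N_b$ is the largest $n$ with $E_n<E_{n-1}$;
- $N_c$ is the largest $n$ for which $E_n$ is an eigenvalue.

It is standard that $E_n\le E_{n-1}$ and $N_b\le N_c$ (see [Se]).

### Previous results

For $B=0$, Lieb [Li] proved $N_c<2Z+1$, and a recent preprint [O] claims $N_b\le Z+C$. For excess-charge estimates in the semiclassical range $B\ll Z^3$, see [Iv].

Stronger fields change the answer at leading order. Lieb, Solovej and Yngvason [LSY1] proved
$$\liminf N_b/Z\ge2\qquad\text{as } Z\to\infty,\ B/Z^3\to\infty .$$
They conjectured that $2$ is also an upper bound (see the account in [BR2]).

Brummelhuis and Ruskai attacked this conjecture in one-dimensional models. They obtained $2Z+1+c\sqrt B$ in [BR1], and $O(Z\ln^2Z)$ for $B=Z^p$ in [BR2]. For $H_n$ itself, Seiringer [Se] proved
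$$N_c<2Z+1+CZ^{1/3}+CZ\min\big\{(B/Z^3)^{2/5},\,1+\ln^2(B/Z^3)\big\}.\tag{1}$$
Nam [Na] improved the constants, but his bound also contains the term $Z\ln^2(B/Z^3)$. To my knowledge, it has not been known even that $N_c/Z$ stays bounded in any regime with $B/Z^3\to\infty$.

### New results

Set
$$L=\max\{3,\ln(B/Z^3)\},\qquad \eta=\frac1Z+\frac{\ln L}L .$$

**Theorem 1.** There is an absolute constant $C$ such that for all $Z\ge1$ and $B\ge0$,
$$2Z-CZ\eta^{1/3}\ \le\ N_b\ \le\ N_c\ \le\ 2Z+CZ\eta^{1/3}+C\ln L .$$

**Corollary.** If $Z\to\infty$, $B/Z^3\to\infty$ and $\ln\ln B=o(Z)$, then $N_b/Z\to2$ and $N_c/Z\to2$.

The corollary covers $B=Z^p$ for every $p>3$, and $B=\exp(Z^p)$ for every $p>0$. Theorem 1 also gives $N_c\le CZ$ uniformly for $0\le B\le e^{e^Z}$. At fixed $Z$ it lowers the known bound from $O(\ln^2B)$ to $O(\ln\ln B)$.

**Theorem 2.** There are absolute constants $c,C>0$ such that for all $Z\ge1$, $B\ge0$ and $n\ge2Z+CZ\eta^{1/3}$,
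$$E_{n-1}-E_n\le CL^2e^{-c(n-2Z)} .$$

For comparison, a typical electron in a hyperstrong field has energy of order $Z^2L^2$.

**What is not proved.** I do not remove the term $\ln L$. The conjecture therefore remains open for fields that are doubly exponential in $Z$, as does the conjectured $B$-independent bound $N_c\le aZ+b$ recorded in [BD]. By [BSY], removing this term would imply that the delta atom of Section 2 binds only finitely many particles for each $Z$. That problem is listed as open in [BD].

### Method

The proof has four steps.

1. The Coulomb kernel is an average of delta functions on planes. This classical identity bounds $H_n$ below by an average of one-dimensional delta atoms, as an operator inequality.
2. It follows that an electron outside a thin tube around the field axis is repelled by the rest of the atom.
3. A sum rule for magnetic translations then shows that almost all electrons near the nucleus lie in a thin tube.
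4. In the tube the repulsion is enhanced by a factor $L$. This pays for the localization error that causes the logarithm in (1).

Step 4 uses Lieb's multiplier method [Li] with a quadratic weight, as in [Na]. Combining energy asymptotics near the nucleus with a multiplier estimate outside goes back to [SSS, So].

### Conventions

Besides standard inequalities, we use two published results. The first is (1), in the form $N_c\le C_0ZL^2$. The second is the magnetic Lieb–Thirring inequality [LSY2]: for $W\ge0$, on the antisymmetric space,
$$\sum_i\big(T_i-W(x_i)\big)\ge-C\Big(B\int W^{3/2}+\int W^{5/2}\Big).\tag{2}$$

The letters $c,C$ denote positive absolute constants. Operator inequalities are meant in the sense of forms.

If $L$ is bounded, then $\eta\ge c$ and $N_c\le CZ$, so both theorems hold trivially. We therefore assume $L\ge L_0$, where the absolute constant $L_0$ is chosen after all the others. Thus $B=Z^3e^L$. The length of the atom along the field is
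$$\ell=\frac1{ZL}.$$

## 2. The delta atom

On $H^1(\mathbb R^n)$, with no symmetry restriction, consider the form
$$h_n=\sum_i\big(-\partial_{s_i}^2-Z\delta(s_i)\big)+\sum_{i<j}\delta(s_i-s_j).$$
Let $e_n$ be its ground state energy, with $e_0=0$. The sequence $e_n$ is nonincreasing. The infimum may be taken over symmetric functions, since replacing $|\Phi|^2$ by its symmetrization does not increase the energy.

**Lemma 1.**

(a) $e_{\lceil2Z\rceil}\le-Z^3/6$.

(b) $e_n\ge-\frac16Z^3-\frac12Z^2$, and $e_n\ge-\frac16(Z+1)^3+\frac16(Z+1-n/2)_+^3$.

(c) For every $R>0$,
$$h_n\ge-\frac{Z^3}6-\frac{Z^2}2+\frac1{4R^2}\Big(n-2Z-2-2\,\#\{i:|s_i|\ge R\}\Big).$$

*Proof.* (a) Take the hyperstrong profile of [LSY1], $\psi(s)=\sqrt2/(|s|+2/Z)$. It satisfies
$$\int\psi^2=2Z,\qquad \int\psi'^2=\tfrac12\int\psi^4=\frac{Z^3}6,\qquad Z\psi(0)^2=\frac{Z^3}2 .$$
For $n=\lceil2Z\rceil$ the normalized product state has energy $\frac n{2Z}\big(-\frac{Z^3}3+\frac{n-1}{2Z}\frac{Z^3}6\big)\le-\frac{Z^3}6$.

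(b), (c) We complete squares, in a way suggested by the solvable models of [Ga, BSY]. Cut $\mathbb R^n$ into cells by the hyperplanes $s_i=0$ and $s_i=s_j$. Give each cell half of the delta term on each of its faces.

In a given cell, let $t_1<\dots<t_m$ be the distances from the origin of the particles on one side. Let $X_k$ be bounded Lipschitz functions with
$$X_1(0)=Z/2,\qquad X_k(t)-X_{k+1}(t)\le1/2 .$$
Sum the inequalities
$$|\partial_{t_k}\Phi|^2\ge-X_k(t_k)\,\partial_{t_k}|\Phi|^2-X_k(t_k)^2|\Phi|^2$$
and integrate by parts. The face $t_1=0$ gets the total coefficient $X_1(0)-Z/2=0$. The face $t_k=t_{k+1}$ gets $X_{k+1}-X_k+\frac12\ge0$. Hence
$$h_n\ge\sum_{\text{both sides}}\ \sum_k\,(X_k'-X_k^2)(t_k).\tag{3}$$

First take $X_k=\kappa_k:=\frac12(Z-k+1)_+$. The first bound in (b) follows from $2\sum_k\kappa_k^2\le Z^3/6+Z^2/2$. Each $\kappa_k$ occurs at most twice in (3), so also
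$$-e_n\le\frac14\sum_{j=0}^{n-1}(Z-\lfloor j/2\rfloor)_+^2\le\frac14\int_0^n(Z+1-t/2)_+^2\,dt .$$
This is the second bound.

For (c), keep $X_k=\kappa_k$ for $k\le\lceil Z\rceil$, and take $X_k(t)=\min(t,R)/(2R^2)$ for $k>\lceil Z\rceil$. At least $n-2Z-2$ particles are of the second kind. Each of them contributes at least $(1-2\cdot1_{t_k\ge R})/(4R^2)$ to (3). ∎

The next lemma says that a state of low energy has strictly more than $Z$ particles near the nucleus.

**Lemma 2.** There are constants $c_0\in(0,1)$ and $K_0,C_1\ge1$ with the following property. For each $Z\ge1$ there is an integer $n_*$, with $Z<n_*\le2Z+C$, such that for all $n$
$$h_n\ge e_{n_*}+c_0Z^2\Big[\big(1+\tfrac{c_0}2\big)Z-\min\big(\#\{i:|s_i|<K_0/Z\},\,C_1Z\big)\Big].\tag{4}$$

*Proof.* Let $\Phi$ be a normalized $n$-particle state with $h_n[\Phi]\le0$ and one-particle density $\rho$. Then $\|\rho\|_\infty\le\sqrt n\,\|\nabla\Phi\|$ and $\|\nabla\Phi\|^2\le Z\rho(0)$. Therefore
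$$\|\nabla\Phi\|^2\le nZ^2,\qquad\|\rho\|_\infty\le nZ.\tag{5}$$
In particular, at least half of $\rho$ lies in $|s|\ge1/(4Z)$.

Set $c_0=2^{-21}$ and
$$f(s)=e^{-2^{-11}Z|s|}\big(1-2^{-6}\min(4Z|s|,1)\big).$$
For $n\le(1+c_0)Z$,
$$\int f'^2-Zf(0)^2+\int f^2\rho\le(2^{-8}+2^{-10})Z-Z+(1-2^{-7})n\le-2^{-9}Z .$$
Also $\|f\|^2\le2^{11}/Z$. The trial state $\Phi\otimes f$ thus gives $e_{n+1}\le e_n-2c_0Z^2$ for $0\le n\le(1+c_0)Z$.

Let $n_*$ minimize $e_n+c_0Z^2n$. By the last inequality, $n_*>(1+c_0)Z$. By Lemma 1(a,b), $n_*\le\lceil2Z\rceil+1/(2c_0)$. For every $m\ge0$ we have
$$e_m\ge e_{n_*}+c_0Z^2\big((1+c_0)Z-m\big).\tag{6}$$

Now let $R=K_0/Z$. Decompose $\mathbb R^n$ according to which particles lie in $(-R,R)$, and drop the nonnegative terms involving the others. If $m$ particles are inside, what remains is $h_m$ on $(-R,R)^m$ with no boundary condition. This form has two lower bounds.

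- It is at least $e_m-Cm/R^2$. To see this, apply IMS localization in each variable, with $\chi^2+\tilde\chi^2=1$, $\chi=1$ near $0$, and $\chi$ supported in $(-R,R)$. The $k\le m$ particles carrying $\chi$ have energy at least $e_k\ge e_m$. The terms involving the other particles are nonnegative.
- It is at least $-CZ^3$, with $C$ independent of $K_0\ge1$. This is (3) with $X_k(t)=\kappa_k(1-t/R)$, which produces no boundary term at $t=R$.

Choose $C_1$ so large that the second bound gives (4) when $m>C_1Z$. Then choose $K_0$ so large that the first bound and (6) give (4) when $m\le C_1Z$. ∎

## 3. The Coulomb atom as an average of delta atoms

Put
$$M^2=e^LL^4,\qquad\Lambda=\ln(1+M^2),\qquad\lambda=\frac\Lambda{1-1/L}.$$
Then $L\le\Lambda\le\lambda\le2L$ and $\lambda\Lambda=L^2+O(L\ln L)$. Let $\mathbb P$ and $\mathbb E$ refer to the probability measure
$$\frac{1_{|\xi|\le M}\,d^2\xi}{\pi\Lambda(1+|\xi|^2)}$$
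on $\mathbb R^2$. Define $s_\xi(x)=\lambda(z+\xi\cdot y)$.

**Lemma 3.** Let $n\le C_0ZL^2$. Let $F_\xi(s_1,\dots,s_n)$ be bounded and measurable in $(\xi,s)$, and suppose $h_n\ge F_\xi$ for every $\xi$. Then
$$H_n\ge\lambda\Lambda\,\mathbb E\,F_\xi\big(s_\xi(x_1),\dots,s_\xi(x_n)\big)-CZ^3.\tag{7}$$
Moreover,
$$H_n\ge\tfrac12\sum_iT_i-nZ^2\Lambda^2-CZ^3.\tag{8}$$

*Proof.* For $y\ne0$, direct integration gives
$$v(x):=\Lambda\,\mathbb E\,\delta(z+\xi\cdot y)=\frac2{\pi|x|}\arctan\frac{\sqrt{(M^2r^2-z^2)_+}}{|x|}\le\frac1{|x|}.\tag{9}$$
Let $u=1/|x|-v$. We always have $u\le1/|z|$. If $Mr\ge2|z|$, then $u\le\frac2\pi(M^2r^2-z^2)^{-1/2}\le1/(Mr)$. Hence $u\le3/(|z|+Mr)$, and by scaling
$$\int(u-\tau)_+^p\le CM^{-2}\tau^{p-3}\qquad(p=\tfrac32,\tfrac52).$$
Take $\tau=Z/L^2$ and apply (2) with $W=LZ(u-\tau)_+$. This gives
$$\sum_i\big(L^{-1}T_i-Zu(x_i)\big)\ge-nZ\tau-CM^{-2}\big(BL^{7/2}+Z^2L^{5/2}\big)\ge-CZ^3.\tag{10}$$

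Use $T\ge p_z^2$ for the remaining kinetic energy, and (9) for the repulsion. With $\zeta_i=z_i+\xi\cdot y_i$ we get
$$H_n+CZ^3\ge\mathbb E\Big[(1-L^{-1})\sum_ip_{z_i}^2-\Lambda Z\sum_i\delta(\zeta_i)+\Lambda\sum_{i<j}\delta(\zeta_i-\zeta_j)\Big].$$
Fix $\xi$, the spins and all the $y_i$. Then $z_i\mapsto\zeta_i$ is a translation, and the bracket is exactly $\lambda\Lambda h_n$ in the variables $s_i=\lambda\zeta_i$. This proves (7).

For (8), drop the repulsion and combine (10) with
$$\tfrac14p_z^2-Zv=\mathbb E\big[\tfrac14p_z^2-Z\Lambda\delta(z+\xi\cdot y)\big]\ge-Z^2\Lambda^2 .\qquad∎$$

The matching upper bound uses the Slater ansatz of [BR2] and the delta approximation of [BSY].

**Lemma 4.** For $n=n_*$ and for $n=\lceil2Z\rceil$, we have $E_n\le L^2e_n+CZ^3L\ln L$.

*Proof.* In both cases $\max(2,Z)\le n\le CZ$. Let $\Phi$ be a symmetric near-minimizer of $h_n$, and let $\Phi_L(z)=L^{n/2}\Phi(Lz)$. By (5), $\|\partial_1\Phi_L\|\le1/\ell$.

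Let $F$ be the probability density of $z_1$, or of $z_1-z_2$, in the state $\Phi_L$. In both cases $F(t)=\|g(t)\|^2$ for a vector-valued function $g$ with $\|g\|_2=1$ and $\|g'\|_2\le1/\ell$. Therefore $F\le1/\ell$ and $|F(t)-F(0)|\le2\ell^{-3/2}|t|^{1/2}$. Splitting the integral at $|t|=\ell$ gives, for all $r>0$,
$$\Big|\int\frac{F(t)\,dt}{\sqrt{t^2+r^2}}-2F(0)\operatorname{arsinh}\frac\ell r\Big|\le\frac9\ell.\tag{11}$$

Multiply $\Phi_L$ by the Slater determinant, in the variables $y_i$, of the first $n$ lowest-Landau orbitals, with all spins down. On this state $T_i$ acts as $p_{z_i}^2$.

We have $\langle|y_1|^2\rangle=(n+1)/B$. The one-particle density of the determinant is at most $B/2\pi$, and its pair density is at most the product of the one-particle densities. So $y_1-y_2$ has probability density at most $B/n$, and $\langle|y_1-y_2|^{-1}\rangle\le C\sqrt{B/Z}$.

Use $\ln t\le\operatorname{arsinh}t\le\ln(1+2t)$ and Jensen's inequality to get
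$$\Big\langle2\operatorname{arsinh}\frac\ell{|y_1|}\Big\rangle\ge L-C\ln L,\qquad\Big\langle2\operatorname{arsinh}\frac\ell{|y_1-y_2|}\Big\rangle\le L+C .$$
By (11), the energy of the trial state is at most $L^2h_n[\Phi]+C(nZ+n^2)\ell^{-1}\ln L$. ∎

**Proof of the lower bound in Theorem 1.** Apply (7) with the constant $F_\xi=e_{N_b}$. Since $E_{N_b}=\min_nE_n$, Lemmas 4 and 1(a) give
$$\lambda\Lambda\,e_{N_b}-CZ^3\le E_{N_b}\le-\tfrac16Z^3L^2+CZ^3L\ln L .$$
By Lemma 1(b), $(Z+1-N_b/2)_+^3\le CZ^3\eta$. ∎

The remaining assertions will follow from the next statement.

**Proposition.** Suppose $E_N$ is an eigenvalue of $H_N$, and let $I=E_{N-1}-E_N\ge0$. Then
$$N\le2Z+CZ\eta^{1/3}+C\ln\Big(2+\frac{L^2}{1+I}\Big).\tag{12}$$

Sections 4–7 prove it. Since $Z\eta^{1/3}\ge1$, we may assume $N\ge\max(n_*,\lceil2Z\rceil)$. We also know $N\le C_0ZL^2$. Lemma 4 gives
$$E_N\le L^2\min\big(e_{n_*},-Z^3/6\big)+CZ^3L\ln L.\tag{13}$$
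From now on $\Psi$ is a normalized ground state, $\rho$ is its one-particle density, and $\langle\cdot\rangle$ denotes expectation in $\Psi$.

## 4. Overscreening

We single out the first electron and write $x=x_1$. On $\mathcal H=L^2(\mathbb R^3;\mathbb C^2)\otimes\bigwedge^{N-1}L^2(\mathbb R^3;\mathbb C^2)$,
$$H_N-E_N=T_1+\mathcal V(x),\qquad\mathcal V(x)=G+\sum_{j\ge2}\frac1{|x-x_j|}-\frac Z{|x|},$$
where $G=H_{N-1}-E_N\ge I$ acts on the other electrons.

Put
$$a=\frac{K_0}{Z\lambda},\qquad\gamma=\frac{c_0}4,\qquad\epsilon=\frac\gamma{10},\qquad D=\frac{4a}\epsilon .$$
Both $a$ and $D$ are comparable to $\ell$.

**Lemma 5.**

(a) If $|x|\ge D$, then $\mathcal V(x)\ge I/2+cZ/|x|$.

(b) There is an absolute constant $\theta\in(0,\frac1{12}]$ such that, for each fixed $y$ with $r\ge r_1:=\ell e^{-\theta L}$,
$$\tfrac12p_z^2+\mathcal V(y,z)\ge\frac{cZ}{|x|+\ell}.$$

*Proof.* For $x'=(y',z')$, with $r'=|y'|$, define
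$$q(x')=\mathbb P\big(|z'+\xi\cdot y'|<a\big),\qquad Q=\min\Big(\sum_{j\ge2}q(x_j),\,C_1Z\Big).$$
Apply (7) to (4) with $n=N-1$, and use the concavity of the minimum. Together with (13) this gives
$$G\ge c_0\lambda\Lambda Z^2\big[(1+2\gamma)Z-Q\big]-CZ^3L\ln L .$$
Hence, for $L$ large,
$$Q\ge(1+\gamma)Z-C\ell^2G.\tag{14}$$

By (9), $\Lambda q(x')\le\int_{-a}^a|x'-t\mathbf e|^{-1}dt$. It follows that
$$\Lambda q(x')\le2\operatorname{arsinh}\frac a{r'},\qquad\text{and}\qquad\Lambda q(x')\le\frac{4a}{|x'|}\ \text{ if }|x'|\ge2a.\tag{15}$$
Since $q\le1$, we have $q(x')|x'|\le2a$ for all $x'$.

(a) For $|x|\ge D$,
$$\frac1{|x-x'|}\ge\frac1{|x|+|x'|}\ge\frac{q(x')}{|x|+2a}\ge(1-\epsilon)\frac{q(x')}{|x|}.$$
By (14), $\mathcal V(x)\ge(1-C\ell^2/D)G+cZ/|x|$. Finally $C\ell^2/D\le\frac12$ for $L$ large.

(b) By (a) we may assume $r_1\le r<D$, and we need only treat $z\in J=[-D,D]$. Put
$$\omega=\int_J\frac{dz}{|x|}=2\operatorname{arsinh}\frac Dr .$$
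For $L$ large, $1\le\omega\le3\theta L\le\Lambda/4$. We claim that for every $x'$
$$\int_J\frac{dz}{|x-x'|}\ge(1-2\epsilon)\,\omega\,q(x').\tag{16}$$

If $|x'|\ge2a$, the integral is at least $\frac{2D}{2D+|x'|}\ge\frac a{|x'|}\ge\frac14\Lambda q(x')$, by (15). This suffices.

If $|x'|<2a$, the integral is at least $2\operatorname{arsinh}\frac{D-2a}{r+r'}$. There are two cases.

- If $r'\le\epsilon r$, this is at least $\frac{1-\epsilon/2}{1+\epsilon}\,\omega$, by concavity of arsinh.
- If $r'>\epsilon r$, it is at least $2\operatorname{arsinh}(a/r')\ge\Lambda q(x')$.

This proves (16).

For $g\in H^1(J)$, let $\overline{|g|^2}$ be the mean of $|g|^2$ over $J$. For every $z\in J$,
$$\Big||g(z)|^2-\overline{|g|^2}\Big|\le\epsilon\,\overline{|g|^2}+\frac{4D}\epsilon\int_J|g'|^2 .$$
Fix $x_2,\dots,x_N$. By (16), the repulsion dominates a positive measure on $J$ of mass exactly $(1-2\epsilon)\omega Q$. Thus
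$$\int_J\Big(\sum_{j\ge2}\frac1{|x-x_j|}-\frac Z{|x|}\Big)|g|^2\ge\frac\omega{2D}\big[(1-3\epsilon)Q-(1+\epsilon)Z\big]\int_J|g|^2-\frac{4D\omega(Q+Z)}\epsilon\int_J|g'|^2 .$$
The last coefficient is at most $C\theta$. By (14), the first coefficient is bounded below, as an operator in $x_2,\dots,x_N$, by
$$\frac\omega{2D}\Big(\frac{3\gamma}{10}Z-C\ell^2G\Big)\ge\frac{cZ}\ell-C\theta G .$$
The constants here do not depend on $\theta$. Choosing $\theta$ with $C\theta\le\frac12$ proves (b). ∎

## 5. Confinement to a tube

Let $r_2=\ell e^{-\theta L/2}$.

**Lemma 6.** $\displaystyle\int_{r>r_2,\ |x|\le L/Z}\rho\ \le\ N/L$.

*Proof.* Let $b=B^{-1/2}$. For $L$ large, $2b<r_1$ and $16Zb\le1$.

*Step 1: the Coulomb singularity.* Let $\chi$ be a Lipschitz cutoff with $\chi=1$ on $|x|\le b$, $\chi=0$ on $|x|\ge2b$, and $|\nabla\chi|\le1/b$. The Hardy and diamagnetic inequalities give
$$\big\||x|^{-1}\chi\psi\big\|^2\le4\|\sigma\cdot\Pi\,\chi\psi\|^2+4B\|\chi\psi\|^2 .$$
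Hence
$$\frac{1_{|x|<b}}{|x|^2}\le8T+\frac{12}{b^2}1_{|x|<2b}.\tag{17}$$

From (8), $E_N\le0$ and $N\ge Z$ we get $\langle T_1\rangle\le C\ell^{-2}$. So the probability density of $z_1$ is at most $C/\ell$. Consequently
$$\|\Pi_1\Psi\|\le\frac Cb,\qquad\Big\langle\frac{1_{|x|<b}}{|x|^2}\Big\rangle\le\frac C{b\ell}.\tag{18}$$

*Step 2: a lower bound on $\mathcal H$.* Let $\tilde r=\max(r,b)$. We claim
$$H_N-E_N\ge\frac{cZ}{|x|+\ell}-W(y),\qquad W(y)=CZ^2L^2\,\frac{r_1}{\tilde r}\,1_{r<r_1}.\tag{19}$$
By (17),
$$T_1\ge\tfrac12p_z^2+\frac{Z\,1_{|x|<b}}{|x|}-\frac{12Z}b1_{|x|<2b},$$
so we may argue at fixed $y$. For $r\ge r_1$, the claim is Lemma 5(b).

For $r<r_1$, drop $G$ and the repulsion. The remaining attraction is at most $CZ(z^2+\tilde r^2)^{-1/2}$. Moreover,
$$\int\frac{|g|^2dz}{\sqrt{z^2+\tilde r^2}}\le2\operatorname{arsinh}(\ell/\tilde r)\,\|g\|\|g'\|+\ell^{-1}\|g\|^2 .$$
So the operator at fixed $y$ is at least $-CZ^2\operatorname{arsinh}^2(\ell/\tilde r)-CZ^2L$. Finally,
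$$\operatorname{arsinh}(\ell/\tilde r)\le\ln3+\theta L+\ln(r_1/\tilde r)\le CL\,(r_1/\tilde r)^{1/2}.$$
This proves (19).

*Step 3: a sum rule.* For $w\in\mathbb R^3$, the magnetic translation
$$U_w\psi(x)=e^{-iA(w)\cdot x}\psi(x-w)$$
commutes with $\Pi$. Let it act on the first electron, and put $\phi_w=(1-U_w)\Psi\in\mathcal H$. Since $(H_N-E_N)\Psi=0$,
$$\big(\phi_w,(H_N-E_N)\phi_w\big)=\big(U_w\Psi,(H_N-E_N)U_w\Psi\big)=\big\langle\mathcal V(x+w)-\mathcal V(x)\big\rangle .$$

Average over the sphere $|w|=\beta$, where $\beta=b^2/r_2\le b$. By Newton's theorem the repulsion does not increase, and the attraction changes only where $|x|<\beta$. By (18),
$$\operatorname{avg}_w\big(\phi_w,(H_N-E_N)\phi_w\big)\le Z\Big\langle\frac{1_{|x|<\beta}}{|x|}\Big\rangle\le\frac{CZ\beta}{b\ell}=CZ^2L\,\frac b{r_2}.\tag{20}$$

*Step 4: the size of $\phi_w$.* We have $U_w=e^{i\vartheta}e^{-iw\cdot\Pi}$, with $\vartheta=2w\cdot A(x)$. Therefore
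$$\phi_w=(1-e^{i\vartheta})\Psi+\phi_w',\qquad\|\phi_w'\|\le\beta\|\Pi_1\Psi\|\le Cb/r_2 .$$
For fixed $x$, and $w$ uniform on the sphere, $\vartheta$ is uniform on $[-r/r_2,\,r/r_2]$. So $|1-e^{i\vartheta}|\le r/r_2$ always, and $\operatorname{avg}_w|1-e^{i\vartheta}|^2\ge2(1-\sin1)$ when $r>r_2$. It follows that
$$(\phi_w,W\phi_w)\le CZ^2L^2\,\frac{r_1^2+r_1b}{r_2^2}\le CZ^2L^2e^{-\theta L},$$
$$\operatorname{avg}_w\Big(\phi_w,\frac Z{|x|+\ell}\,\phi_w\Big)\ge c\Big\langle\frac{Z\,1_{r>r_2}}{|x|+\ell}\Big\rangle-CZ^2L\,\frac{b^2}{r_2^2}.$$

Insert these bounds into (19) and (20). Since $b/r_2\le Le^{-\theta L}$, we obtain
$$\Big\langle\frac{1_{r>r_2}}{|x|+\ell}\Big\rangle\le CZL^2e^{-\theta L}.$$
The integral in the lemma is therefore at most $CNL^3e^{-\theta L}\le N/L$. ∎

## 6. Counting the outer electrons

Define
$$\mathcal N(R)=\int_{|x|>R}\rho,\qquad\mathcal J=\ln Z+\ln\Big(2+\frac{L^2}{1+I}\Big).$$

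**Lemma 7.** For all $K\ge1$, $\ \mathcal N(K\ell)\le C(\mathcal J+N/K)$.

*Proof.* For a bounded real Lipschitz function $f$ of $x=x_1$, the eigenvalue equation gives
$$\big(f\Psi,(T_1+\mathcal V)f\Psi\big)=\langle|\nabla f|^2\rangle.\tag{21}$$

*Large radii.* Let $R\ge D$. Take $f=\min\big((\sqrt{|x|}-\sqrt R)_+,\,t\big)$ in (21), use Lemma 5(a) and $T_1\ge0$, and let $t\to\infty$. We have $|\nabla f|^2\le1_{|x|>R}/(4R)$, and in the limit $f^2\ge|x|/4$ for $|x|\ge4R$. Hence
$$(cZR+2IR^2)\,\mathcal N(4R)\le\mathcal N(R).$$
Set
$$S=K_1\min\big(Z^{-1},\max(\ell,I^{-1/2})\big),$$
where $I^{-1/2}=\infty$ if $I=0$. If the constant $K_1$ is large enough, then $S\ge D$ and
$$\mathcal N(4R)\le\tfrac1{16}\mathcal N(R)\qquad\text{for }R\ge S.\tag{22}$$
Note that $\ln(4S/\ell)\le C\mathcal J$, and that $4S\le L/Z$ for $L$ large.

*Intermediate radii.* Let $\ell\le R<S$. Take $f=\min\big((|x|-R)_+,\,4S\big)$ in (21), and drop $G\ge0$. We have $|\nabla f|^2+Zf^2/|x|\le C1_{|x|>R}$, and
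$$f^2|\partial_z\Psi|^2\le2|\partial_z(f\Psi)|^2+2|\nabla f|^2|\Psi|^2 .$$
Summing over the electrons gives
$$\sum_i\int f(x_i)^2\,\mathcal E_i\le C\mathcal N(R),\qquad\mathcal E_i=|\partial_{z_i}\Psi|^2+\sum_{j\ne i}\frac{|\Psi|^2}{|x_i-x_j|}.\tag{23}$$

Consider the radii $R_k=2^kR$ with $k\ge1$ and $R_k\le4S$. There are at most $C\mathcal J$ of them. Cut each of the intervals $\pm(R_k,2R_k]$ into $p$ equal parts, where the absolute constant $p$ is fixed below. Each part $J'$ has length $d=R_k/p$ and defines a cell $\Omega=\{r\le r_2\}\times J'$. On this cell $f\ge pd/2$.

If $x'\in\Omega$ and $r\le r_2$, then for $L$ large
$$\int_{J'}\frac{dz}{|x-x'|}\ge\operatorname{arsinh}\frac d{4r_2}\ge\frac{\theta L}2-\ln p\ge\frac{\theta L}4 .$$

Freeze all variables except $z_i$, with $|y_i|\le r_2$. Suppose that at least $1/(Ld)$ of the other electrons lie in $\Omega$. Then the measure $d\mu=\sum_{j\ne i}|x_i-x_j|^{-1}dz_i$ satisfies $\mu(J')\ge\theta/(4d)$. For $g\in H^1(J')$ it follows that
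$$\int_{J'}|g|^2\le\frac{2d}{\mu(J')}\int_{J'}|g|^2d\mu+2d^2\int_{J'}|g'|^2\le Cd^2\Big(\int_{J'}|g|^2d\mu+\int_{J'}|g'|^2\Big).$$

If $\Omega$ contains at least $1+1/(Ld)$ electrons, the supposition holds for each of them. Therefore
$$\int_\Omega\rho\le1+\frac1{Ld}+\frac C{p^2}\sum_i\int1_\Omega(x_i)f(x_i)^2\,\mathcal E_i ,$$
with $C$ independent of $p$.

The cells are disjoint, and they cover $\{4R<|x|\le4S,\ r\le r_2\}$. Sum over the cells, and use (23) and Lemma 6:
$$\mathcal N(4R)-\mathcal N(4S)\le Cp\mathcal J+\frac{2p^2}{LR}+\frac C{p^2}\mathcal N(R)+\frac NL .$$
Fix $p$ so that $C/p^2\le1/16$. By (22), $\mathcal N(4S)\le\mathcal N(R)/16$. Also $1/(LR)=Z\ell/R\le N\ell/R$ and $1/L\le K_1\ell/R$. Thus
$$\mathcal N(4R)\le\tfrac18\mathcal N(R)+C\big(\mathcal J+N\ell/R\big).$$

By (22), this inequality holds for $R\ge S$ as well. Starting from $\mathcal N(\ell)\le N$, induction gives $\mathcal N(4^j\ell)\le C(\mathcal J+4^{-j}N)$ for all $j\ge0$. ∎

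## 7. Conclusion of the proofs

**Proof of the Proposition.** Let $1\le K\le L$, and let $\Xi=\{|\xi|\le e^{\theta L/2}\}$. Then
$$\mathbb P(\Xi)=\frac{\ln(1+e^{\theta L})}\Lambda\ge\frac\theta2 .$$

If $\xi\in\Xi$, $|x|\le K\ell$ and $r\le r_2$, then $|s_\xi(x)|\le\lambda(K+1)\ell<5K/Z$. By Lemmas 6 and 7, every $\xi\in\Xi$ therefore satisfies
$$\big\langle\#\{i:|s_\xi(x_i)|\ge5K/Z\}\big\rangle\le\mathcal N(K\ell)+\frac NL\le C\Big(\mathcal J+\frac NK\Big).$$

Apply (7) in the state $\Psi$. For $\xi\in\Xi$, let $F_\xi$ be the right side of Lemma 1(c) with $R=5K/Z$. For $\xi\notin\Xi$, let $F_\xi=-Z^3/6-Z^2/2$. Comparing with (13) and dividing by $\lambda\Lambda$ gives
$$\mathbb P(\Xi)\,\frac{Z^2}{100K^2}\Big(N-2Z-2-C\mathcal J-\frac{CN}K\Big)\le CZ^3\eta .$$
Hence, with an absolute constant $C_2\ge1$,
$$N\le2Z+C_2\Big(K^2Z\eta+\frac NK+\mathcal J\Big).\tag{24}$$

Choose $K=\max(2C_2,\eta^{-1/3})$. Then $K\le L$ and $K\le C\eta^{-1/3}$. Absorbing the term $C_2N/K\le N/2$ in (24) gives $N\le C(Z+\mathcal J)$. Inserting this back into (24) gives
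$$N\le2Z+CZ\eta^{1/3}+C\mathcal J .$$
Since $\ln Z\le Z^{2/3}\le Z\eta^{1/3}$, this is (12). ∎

**Proof of Theorem 1.** The lower bound was proved in Section 3. The upper bound is (12) with $N=N_c$ and $I\ge0$. ∎

**Proof of Theorem 2.** We may assume $I=E_{n-1}-E_n>0$. Then $E_n$ is an eigenvalue by the HVZ theorem, so (12) applies with $N=n$. If the constant in the hypothesis is large enough, (12) gives
$$\ln(2+L^2/I)\ge c(n-2Z)\ge\ln4 .$$
Hence $I\le2L^2e^{-c(n-2Z)}$. ∎
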